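\documentclass[10pt]{amsart}

\usepackage{amsmath, amssymb, amsthm}
\usepackage{hyperref}
\usepackage[margin=1in]{geometry}

\def \C{\mathbb{C}}
\def \Z{\mathbb{Z}}
\def \R{\mathbb{R}}
\def \Q{\mathbb{Q}}
\def \F{\mathbb{F}}
\def \Sph{\mathbb{S}}
\def \A{\mathcal{A}}
\def \E{\mathcal{E}}
\def \M{\mathcal{M}}
\def \P{{\bf P}}
\def \h{{\bf h}}
\def \e{{\bf e}}
\def \one{{\bf 1}}
\def \MVol{\operatorname{MVol}}
\def \cov{\operatorname{cov}}
\def \im{\operatorname{im}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{problem}[theorem]{Problem}

\begin{document}
\title{A converse to the Alexandrov--Fenchel inequality, tropical surfaces and matroids}
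\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Kaveh, Khovanskii and Spink proved an Alexandrov--Fenchel inequality for the mixed volumes attached to an arbitrary polymatroid. We prove the converse. An effective two-dimensional tropical fan satisfies the Alexandrov--Fenchel inequality if and only if a multiple of it is a linear projection of the Bergman fan of a rank three matroid. In particular, the tropicalization of every irreducible surface in a torus, in any characteristic, is such a projection up to a multiple. We extend this to convex bodies: a monotone translation invariant valuation of degree two satisfies the Brunn--Minkowski inequality if and only if it is a limit of valuations coming from rank three matroids. The proofs turn the Hodge index inequality into a block design.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}
Fix a torus $T$ of dimension $n \geq 2$ over an algebraically closed field of any characteristic, with character lattice $M$ and dual lattice $N$. Let $Y \subset T$ be a surface and let $P, Q \subset M_\R$ be lattice polytopes. Two generic Laurent polynomials with Newton polytopes $P$ and $Q$ have finitely many common zeros on $Y$. Their number, counted with multiplicity, depends only on the class of $Y$ in the ring of conditions, that is, on the tropical fan $Z$ of $Y$. We denote this number by $Z \cdot P \cdot Q$.

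By a \emph{tropical surface} we mean any nonzero two-dimensional rational fan in $N_\R$ with positive rational weights satisfying the balancing condition. The number $Z \cdot P \cdot Q$ makes sense for every tropical surface, and it extends to a symmetric bilinear form $Z \cdot f \cdot g$ on piecewise linear functions (Section \ref{sec-networks}). We say that $Z$ \emph{satisfies the Alexandrov--Fenchel inequality} if for all lattice polytopes $P$, $Q$ we have:
\begin{equation} \label{equ-AF}
(Z \cdot P \cdot Q)^2 \geq (Z \cdot P \cdot P)(Z \cdot Q \cdot Q). \tag{AF}
\end{equation}

The classical inequality for mixed volumes is the case $Z = [C_1] \cdots [C_{n-2}]$, where $[C_i]$ is the tropical hypersurface of a lattice polytope $C_i$. The Hodge index theorem gives \eqref{equ-AF} for the tropicalization of an irreducible surface. A third family of examples comes from the theory of vector-valued Laurent polynomials \cite{KKS}. Let $\P$ be a polymatroid of rank $r$ on a finite set $\A \subset \Z^k$. Its $i$-th \emph{characteristic polytope} $\Delta_i$ is the convex hull of those sums $\alpha_1 + \cdots + \alpha_i$ of elements of $\A$ in which, for every $S \subset \A$, the number of terms from $S$ is at most the rank of $S$. For $r = k-2$ one puts:
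$$\MVol_k(\h_\P, P, Q) = \MVol_k(\Delta_1, \Delta_2 - \Delta_1, \ldots, \Delta_r - \Delta_{r-1}, P, Q).$$
If $\P$ comes from a complex subspace arrangement, $k!$ times this number counts the solutions of a generic vector-valued system. The following holds whether or not it does.

\begin{theorem}[Kaveh--Khovanskii--Spink {\cite[Theorem 9.3]{KKS}}] \label{th-KKS}
For every polymatroid $\P$ of rank $k-2$ on a finite subset of $\Z^k$ and all convex bodies $P, Q \subset \R^k$ we have:
$$\MVol_k(\h_\P, P, Q)^2 \geq \MVol_k(\h_\P, P, P) \MVol_k(\h_\P, Q, Q).$$
\end{theorem}

Not every tropical surface satisfies \eqref{equ-AF}. The union of two complementary planes in $\R^4$ does not, and Babaee and Huh \cite{BH} found a counterexample which is connected in codimension one and has only one balanced weight up to scaling. This raises the following problem.

\begin{problem} \label{problem-1}
Describe the tropical surfaces which satisfy the Alexandrov--Fenchel inequality. Which of them are accounted for by polymatroids?
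\end{problem}

\subsection{Main results}
We show that polymatroids account for all of them, and that matroids of rank three suffice. A simple matroid $\M$ of rank three on a set $E$ has a \emph{Bergman fan} $\Sigma_\M$, which is a tropical surface in $\R^E/\R\one$ (Section \ref{sec-Bergman}). The following is proved in Section \ref{sec-converse}.

\begin{theorem}[Converse to the Alexandrov--Fenchel inequality] \label{th-main}
For a tropical surface $Z$ in $N_\R$ the following are equivalent.
\begin{itemize}
\item[(a)] $Z$ satisfies the Alexandrov--Fenchel inequality.
\item[(b)] The form $Z \cdot f \cdot g$ is not positive definite on any two-dimensional space of piecewise linear functions.
\item[(c)] There are a simple rank three matroid $\M$ on a finite set $E$, a homomorphism $\pi: \Z^E/\Z\one \to N$ and an integer $\lambda > 0$ such that:
$$\pi_* \Sigma_\M = \lambda Z.$$
\item[(d)] There are a polymatroid $\P$ of rank $k-2$ on a finite subset of some $\Z^k$, a homomorphism $\iota: M \to \Z^k$ and a number $c > 0$ such that for all lattice polytopes $P$, $Q$:
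$$Z \cdot P \cdot Q = c \MVol_k(\h_\P, \iota P, \iota Q).$$
\end{itemize}
\end{theorem}

The new implication is (b) $\Rightarrow$ (c). Its conclusion is an exact equality of weighted fans, and it needs no smoothness, genericity or strictness assumption on $Z$.

\begin{corollary} \label{cor-main}
Each of the following tropical surfaces has a positive multiple which is a linear projection of the Bergman fan of a rank three matroid.
\begin{itemize}
\item[(a)] The tropicalization of any irreducible surface in $T$.
\item[(b)] Any nonzero product $[Y][C_1] \cdots [C_{d-2}]$, where $[Y]$ is the tropicalization of an irreducible subvariety of dimension $d \geq 2$ and the $C_i$ are lattice polytopes.
\end{itemize}
\end{corollary}

Thus, once the $C_i$ are fixed, the Khovanskii--Teissier inequality on $Y$ is the inequality of a single rank three matroid. Taking $Y = T$, the same is true of the classical Alexandrov--Fenchel inequality.

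Our second theorem removes all polyhedral assumptions. Recall that a real function $\phi$ on convex bodies is a \emph{valuation} if $\phi(K \cup K') + \phi(K \cap K') = \phi(K) + \phi(K')$ whenever $K \cup K'$ is convex. By a \emph{matroid area} we mean a function on convex bodies in $M_\R$ of the form:
$$K \mapsto c\, (\pi_* \Sigma_\M) \cdot K \cdot K,$$
with $c > 0$ and $\M$, $\pi$ as in Theorem \ref{th-main}(c). The following is proved in Section \ref{sec-valuations}.

\begin{theorem}[Converse to the Brunn--Minkowski inequality in degree two] \label{th-valuations}
Let $\phi$ be a valuation on convex bodies in $M_\R$ which is translation invariant, increasing under inclusion and homogeneous of degree two. Then the inequality
$$\phi(K + K')^{1/2} \geq \phi(K)^{1/2} + \phi(K')^{1/2}$$
holds for all convex bodies $K$, $K'$ if and only if $\phi$ is the pointwise limit of a sequence of matroid areas.
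\end{theorem}

\subsection{Method and earlier work}
Let $v_i$, $i \in I$, generate the rays of $Z$ and let $W$ be its intersection matrix. We scale the $v_i$ suitably, so that in particular their sum is zero, and we let $J$ be the matrix of ones. The signature condition on $W$ can then be rewritten as an identity
$$\mu W = L J - \sum_k m_k m_k^{\top},$$
where each $m_k$ is a linear relation among the $v_i$ with positive integer coefficients. We read this identity as the counting condition for a block design. The design has many points of each colour $i$, and its blocks have the $m_k$ as their colour counts. We make the blocks into lines of a matroid and send every point of colour $i$ to $v_i$. The cones of the Bergman fan belonging to blocks collapse, and the pairs of points lying in no block cover $Z$ with constant multiplicity. The design is built by Wilson's cyclotomic method \cite{Wilson}.

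The Hodge index inequality for Bergman fans is the simplest case of \cite{AHK}. Its use as a test for tropical surfaces goes back to Huh \cite{Huh} and Babaee--Huh \cite{BH}. It is also the local axiom for Cartwright's tropical complexes \cite{Cartwright} and the basic case in Ross's theory of Lorentzian fans \cite{Ross}. Further inequalities in the direction of Theorem \ref{th-KKS} have since been obtained in \cite{LP, LS, Spink}.

The closest converse statements known to us are those of Huh \cite{Huh12} and Huang--Huh--Micha\l ek--Wang--Wang \cite{HHMWW}. They realize log-concave sequences and Lorentzian quadratic forms, up to multiples, by subvarieties of products of projective spaces. There one prescribes the intersection numbers of finitely many nef classes. In Theorem \ref{th-main} one prescribes the whole class in the ring of conditions, and hence the intersection numbers of all polytopes at once. Complex varieties do not suffice for this (Remark \ref{rem-nonrep}). Huh \cite{Huh} asked whether matroid classes are limits of classes of algebraic varieties. Corollary \ref{cor-main}(a) settles the reverse comparison for surfaces, and no limit is needed.

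In Section \ref{sec-valuations} we treat the Alexandrov--Fenchel inequality as a spectral gap. This idea is due to Hilbert. Its formulation through Dirichlet forms for non-smooth mixed volumes is due to Shenfeld and van Handel \cite{SvH}.

\begin{remark}
Our theorems concern two-dimensional classes, which is where the inequality \eqref{equ-AF} takes place. In Corollary \ref{cor-main}(b) the matroid depends on the $C_i$. We do not know whether, for $d \geq 3$, the class $[Y]$ itself is always a limit of multiples of projections of polymatroid classes.
\end{remark}

\bigskip

\noindent{\bf Notation:}
\begin{itemize}
\item $u_K(\xi) = -\min\{\langle \xi, \alpha \rangle \mid \alpha \in K\}$, for a convex body (nonempty compact convex set) $K \subset M_\R$. This convex function on $N_\R$ is the negative of the support function used in \cite{KKS}.
\item Piecewise linear functions are continuous and linear on the cones of a complete rational fan. Weighted fans with a common refinement are identified.
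\item $\one$, the vector of ones, and $J = \one \one^\top$.
\item $\im W$, the column space of a matrix $W$. For a vector $\ell$, we write $\ell > 0$ if all its entries are positive.
\end{itemize}

\section{Intersection matrix of a tropical surface} \label{sec-networks}
We use the standard intersection theory of tropical fans, including push-forward and the projection formula (\cite{FS, AR}). In this section we put it in a form which allows cones to overlap or degenerate.

For linearly independent $v, v' \in N_\Q$, let $[v, v']$ be the cone they span, with weight $|\det(v, v')|$. The determinant is computed in a basis of the lattice $N \cap (\R v + \R v')$. For dependent vectors put $[v, v'] = 0$. For rational $t > 0$ we have:
\begin{equation} \label{equ-bracket}
[tv, v'] = t[v, v'], \qquad [v, v+v'] + [v', v+v'] = [v, v'].
\end{equation}

Let $Z$ be a tropical surface, subdivided into strictly convex cones, and let $v_i$, $i \in I$, be the primitive generators of its rays. Fix an ordering of $I$ and write $Z = \sum_{i<j} W_{ij} [v_i, v_j]$, where $W_{ij} = W_{ji}$ is zero unless $v_i$, $v_j$ span a cone of $Z$. The balancing condition says that there are unique numbers $W_{ii}$ such that:
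\begin{equation} \label{equ-balancing}
\sum_{j \in I} W_{ij} v_j = 0, \quad \forall i \in I.
\end{equation}
We call $W$ the \emph{intersection matrix} of the subdivision. If $f$, $g$ are linear on its cones, the corner locus of $f$ has weight $\sum_j W_{ij} f(v_j)$ on the $i$-th ray, and:
\begin{equation} \label{equ-standard}
Z \cdot f \cdot g = \sum_{i, j} W_{ij} f(v_i) g(v_j).
\end{equation}
For rational polytopes, $Z \cdot P \cdot Q = Z \cdot u_P \cdot u_Q$. The corner locus of a convex function has nonnegative weights, so this number increases with $P$ and with $Q$. Being also bilinear, it is locally Lipschitz in the Hausdorff metric, and it extends by continuity to all convex bodies.

\begin{definition}[Network]
A \emph{network} $(W, v)$ consists of finitely many nonzero vectors $v_i \in N_\Q$, $i \in I$, and a symmetric rational matrix $W$ which has nonnegative off-diagonal entries and satisfies \eqref{equ-balancing}. We put:
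$$Z(W, v) = \sum_{i < j} W_{ij} [v_i, v_j].$$
The network is \emph{hyperbolic} if $W$ has exactly one positive eigenvalue, counted with multiplicity, and there is a vector $\ell > 0$ with $W\ell > 0$.
\end{definition}

Given vectors $v$, $v'$ and a Lipschitz function $f$, let $\dot f$ be the derivative of $s \mapsto f((1-s)v + sv')$ on $[0,1]$. Put:
$$\cov_{f, g}(v, v') = \int_0^1 \dot f \dot g \,ds - \int_0^1 \dot f \,ds \int_0^1 \dot g \,ds.$$
By the Cauchy--Schwarz inequality, $\cov_{f,f} \geq 0$.

\begin{lemma} \label{lem-network}
For any network, $Z = Z(W, v)$ is zero or a tropical surface, and for all piecewise linear $f$, $g$ we have:
\begin{equation} \label{equ-network}
Z \cdot f \cdot g = \sum_{i,j} W_{ij} f(v_i) g(v_j) - \sum_{i<j} W_{ij} \cov_{f,g}(v_i, v_j).
\end{equation}
The same formula, with $f = u_K$ and $g = u_{K'}$, gives $Z \cdot K \cdot K'$ for arbitrary convex bodies.
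\end{lemma}
\begin{proof}
Let $r_i = \sum_j W_{ij}$. Condition \eqref{equ-balancing} reads $r_i v_i + \sum_{j \neq i} W_{ij}(v_j - v_i) = 0$, and the right side of \eqref{equ-network} equals:
\begin{equation} \label{equ-Dirichlet}
\sum_i r_i f(v_i) g(v_i) - \sum_{i<j} W_{ij} \int_0^1 \dot f \dot g \, ds,
\end{equation}
where each integral is taken along the segment from $v_i$ to $v_j$. We simplify the network without changing $Z$ or \eqref{equ-Dirichlet}.

First suppose that $v_j = c v_i$ with $i \neq j$. The matrix $\left(\begin{smallmatrix} -c & 1 \\ 1 & -1/c \end{smallmatrix}\right)$ defines a network on $\{i, j\}$, and we claim that \eqref{equ-Dirichlet} vanishes for it. If $c > 0$, then $(f(v_i), f(v_j))$ is in the kernel of the matrix and $\dot f$ is constant, so both sums in \eqref{equ-network} vanish. If $c < 0$, the segment passes through the origin at $s = 1/(1-c)$. The integral is then $(1-c) f(v_i) g(v_i) + (1 - 1/c) f(v_j) g(v_j)$, which cancels the first sum in \eqref{equ-Dirichlet}. Subtracting multiples of these matrices, we may assume that $W_{ij} = 0$ whenever $i \neq j$ and $v_i$, $v_j$ are dependent.

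Next, we may subdivide a pair $\{i, j\}$ with $W_{ij} > 0$ by a new vector $v_k = (1-s)v_i + sv_j$, where $0 < s < 1$ is rational. We put $W_{ik} = W_{ij}/s$, $W_{kj} = W_{ij}/(1-s)$ and $r_k = 0$, replace $W_{ij}$ by $0$, and keep the other row sums. This preserves \eqref{equ-balancing}, $Z$ and \eqref{equ-Dirichlet}. After finitely many subdivisions the cones form a fan, possibly with repetitions, and $f$, $g$ are linear on each of them. The second sum in \eqref{equ-network} is now zero.

Finally, \eqref{equ-balancing}, $Z$ and the first sum in \eqref{equ-network} are preserved by the rescaling
\begin{equation} \label{equ-rescale}
v_i \mapsto t_i v_i, \qquad W_{ij} \mapsto W_{ij}/(t_i t_j), \qquad t_i \in \Q_{>0}.
\end{equation}
They are also preserved if we merge two indices with the same vector by adding the corresponding rows and columns. So we can make the $v_i$ primitive and distinct. Then \eqref{equ-balancing} is the balancing condition and \eqref{equ-network} is \eqref{equ-standard}.

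For the last claim, approximate $K$ and $K'$ by rational polytopes. On each segment the corresponding convex functions converge, so their derivatives, which are uniformly bounded, converge almost everywhere.
\end{proof}

\section{Projections of Bergman fans} \label{sec-Bergman}
A simple matroid $\M$ of rank three on a finite set $E$ is given by a nonempty family of proper subsets of $E$, called \emph{lines}, such that each line has at least two points and any two points lie on exactly one line. For $x \in E$, let $\e_x \in \Z^E/\Z\one$ be the image of the standard basis vector, and put $\e_F = \sum_{x \in F} \e_x$. The Bergman fan \cite{AK} is:
$$\Sigma_\M = \sum_{F} \sum_{x \in F} [\e_x, \e_F],$$
where $F$ runs over the lines. All these cones are unimodular and have weight $1$.

A homomorphism $\pi: \Z^E/\Z\one \to N$ is the same as a family of vectors $a_x = \pi(\e_x) \in N$ with sum zero. With $a_F = \sum_{x \in F} a_x$, the definition of push-forward gives:
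\begin{equation} \label{equ-push}
\pi_* \Sigma_\M = \sum_F \sum_{x \in F} [a_x, a_F].
\end{equation}
The following observation lets us control this sum.

\begin{lemma} \label{lem-collapse}
Suppose some of the lines of $\M$, called blocks, satisfy $a_F = 0$, and every other line has two points. Then:
$$\pi_* \Sigma_\M = \sum_{\{x, y\}} [a_x, a_y],$$
where the sum is over the pairs of points which are not contained in a block.
\end{lemma}
\begin{proof}
A block contributes zero to \eqref{equ-push}. A line $\{x, y\}$ contributes $[a_x, a_y]$ by \eqref{equ-bracket}.
\end{proof}

\begin{example}
Let $a_i \in \Z^2$, $i \in \Z/6$, be the vectors $(1,0)$, $(1,1)$, $(0,1)$, $(-1,0)$, $(-1,-1)$, $(0,-1)$. Take as blocks the three pairs $\{i, i+3\}$ and the two triples $\{i, i+2, i+4\}$. The remaining pairs are the $\{i, i+1\}$. Hence $\pi_* \Sigma_\M$ is the plane $\R^2$ with weight $1$.
\end{example}

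We also recall the well-known elementary proof of the Hodge index inequality in rank three.

\begin{proposition} \label{prop-easy}
For every piecewise linear function $f$ on $N_\R$ we have:
$$(\pi_* \Sigma_\M) \cdot f \cdot f \leq \Big(\sum_{x \in E} f(a_x)\Big)^2.$$
Consequently $\pi_* \Sigma_\M$ satisfies \eqref{equ-AF} for all convex bodies.
\end{proposition}
\begin{proof}
Consider the following quadratic form in variables indexed by points and lines:
$$\Theta(y) = \Big(\sum_{x} y_x\Big)^2 - \sum_F \Big(y_F - \sum_{x \in F} y_x\Big)^2.$$
Since two points lie on exactly one line, the off-diagonal entries of its matrix are $1$ for incident pairs $(x, F)$ and $0$ otherwise. The values of any linear function on the vectors $\e_x$, $\e_F$ give an element of its kernel. So this matrix is the intersection matrix of $\Sigma_\M$. Put $y_x = f(a_x)$ and $y_F = f(a_F)$. By the projection formula and Lemma \ref{lem-network},
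$$(\pi_* \Sigma_\M) \cdot f \cdot f = \Sigma_\M \cdot (f \circ \pi) \cdot (f \circ \pi) \leq \Theta(y) \leq \Big(\sum_x y_x\Big)^2.$$
Hence the intersection form is not positive definite on any two-dimensional space. A failure of \eqref{equ-AF} for lattice polytopes $P$, $Q$ would make it positive definite on the plane spanned by $u_P$ and $u_Q$. The case of convex bodies follows by scaling and continuity.
\end{proof}

\section{Matroid associated to a hyperbolic network} \label{sec-design}
In this section we prove the following theorem, on which both main results rest.

\begin{theorem} \label{th-network}
Let $(W, v)$ be a hyperbolic network. There are a simple rank three matroid $\M$ on a finite set $E$, a homomorphism $\pi: \Z^E/\Z\one \to N$ and an integer $\lambda > 0$ with $\pi_* \Sigma_\M = \lambda Z(W, v)$.
\end{theorem}

We begin with a normalization. The conditions $\ell > 0$ and $W\ell > 0$ are open, so we can take $\ell$ rational. Put $t = W\ell$. Multiplying $\ell$ by a positive integer, we may assume that $t_i v_i \in N$ for all $i$. Now apply the rescaling \eqref{equ-rescale} and replace each $\ell_i$ by $t_i \ell_i$. This changes neither $Z(W,v)$ nor the signature of $W$. So for the rest of the section we assume:
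\begin{equation} \label{equ-normalization}
v_i \in N, \qquad \ell > 0, \qquad W\ell = \one.
\end{equation}
By \eqref{equ-balancing} and the symmetry of $W$ we have:
\begin{equation} \label{equ-relation}
\sum_i m_i v_i = 0, \quad \forall m \in \im W.
\end{equation}
In particular $\sum_i v_i = 0$, and so $|I| \geq 2$.

\subsection{The intersection matrix as a difference of squares}

\begin{lemma} \label{lem-squares}
There are positive integers $\mu$ and $L$, with $L$ even, and vectors $m_1, \ldots, m_s \in \im W$ with positive integer entries, such that:
\begin{equation} \label{equ-squares}
\mu W = L J - \sum_{k=1}^s m_k m_k^\top.
\end{equation}
They can be chosen so that, for all $i \neq j$:
\begin{equation} \label{equ-room}
\sum_k m_{k,i}\, m_{k,j} \leq L, \qquad \sum_k m_{k,i}(m_{k,i} - 1) \leq L.
\end{equation}
\end{lemma}
\begin{proof}
Let $c = \ell^\top W \ell = \one^\top \ell > 0$. For $y \in \R^I$, the vector $y' = y - c^{-1}(\one^\top y)\ell$ is orthogonal to $\ell$ with respect to $W$. Since $W$ has only one positive eigenvalue,
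$$0 \geq y'^\top W y' = y^\top W y - c^{-1} (\one^\top y)^2.$$
Thus $c^{-1} J - W$ is a rational positive semidefinite matrix, and its column space lies in $\im W$. Completing squares over $\Q$, we write it as $\sum_p c_p w_p w_p^\top$ with rational $c_p > 0$ and integer vectors $w_p \in \im W$.

Take an integer $b$ larger than the absolute values of all the entries of the $w_p$. The vectors $w_p^\pm = b\one \pm w_p$ lie in $\im W$ and have positive integer entries, and:
$$W = \Big(c^{-1} + b^2 \sum_p c_p\Big) J - \sum_p \frac{c_p}{2} \Big(w_p^+ (w_p^+)^\top + w_p^- (w_p^-)^\top\Big).$$
Clearing denominators and repeating vectors, we obtain \eqref{equ-squares}.

The first inequality in \eqref{equ-room} follows from \eqref{equ-squares} because $W_{ij} \geq 0$. If we append the vector $\one$ to the list and increase $L$ by $1$, then \eqref{equ-squares} remains true and the sums $\sum_k m_{k,i}(m_{k,i}-1)$ do not change. Doing this often enough, we get the second inequality and make $L$ even.
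\end{proof}

\subsection{A packing with prescribed colours}
We realize \eqref{equ-squares} by a family of blocks, using the method of \cite{Wilson}. It relies on the following standard consequence of Weil's bound.

\begin{lemma} \label{lem-Weil}
Fix positive integers $L$ and $d$. Let $q \equiv 1 \pmod L$ be a sufficiently large prime and let $C \subset \F_q^*$ be the subgroup of index $L$. For any distinct $y_1, \ldots, y_d \in \F_q$ and any cosets $\gamma_1, \ldots, \gamma_d$ of $C$, there is $x \in \F_q$ with $x - y_l \in \gamma_l$ for all $l$.
\end{lemma}
\begin{proof}
Let $\chi$ be a multiplicative character with kernel $C$. The number of suitable $x$ is:
$$L^{-d} \sum_{0 \leq e_1, \ldots, e_d < L} \ \prod_l \chi(\gamma_l)^{-e_l} \sum_{x \neq y_1, \ldots, y_d} \chi\Big(\prod_l (x - y_l)^{e_l}\Big).$$
If all the $e_l$ vanish, the inner sum is $q - d$. Otherwise the polynomial is not an $L$-th power, and by Weil's bound \cite[Theorem 5.41]{LN} the inner sum has absolute value at most $(d-1)\sqrt{q} + d$. So the number is positive for large $q$.
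\end{proof}

We call $i$ the \emph{colour} of a point $(i, z) \in I \times \F_q$. The \emph{type} of a subset $F \subset I \times \F_q$ is the vector $m(F) \in \Z^I$ which counts its points of each colour.

\begin{proposition} \label{prop-packing}
There are a prime $q$, an integer $\lambda > 0$ and a family $\mathcal{F}$ of proper subsets of $E = I \times \F_q$ such that:
\begin{itemize}
\item[(a)] Each $F \in \mathcal{F}$ has at least two points, and any two points lie in at most one $F \in \mathcal{F}$.
\item[(b)] $m(F) \in \im W$ for all $F \in \mathcal{F}$.
\item[(c)] $q^2 J - \sum_{F \in \mathcal{F}} m(F) m(F)^\top = \lambda W$.
\end{itemize}
\end{proposition}
\begin{proof}
Take $\mu$, $L$ and the $m_k$ from Lemma \ref{lem-squares}. Let $S_1, \ldots, S_s$ be disjoint sets of coloured symbols, where $S_k$ has $m_{k,i}$ symbols of colour $i$. We write $i(p)$ for the colour of a symbol $p$. For $i, j \in I$, possibly equal, let $D_{ij}$ be the set of ordered pairs $(p, p')$ of distinct symbols which lie in the same $S_k$ and have colours $i$ and $j$ respectively. By \eqref{equ-room}, $|D_{ij}| \leq L$.

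Since $L$ is even, $L+1$ is prime to $2L$. By Dirichlet's theorem we can choose an arbitrarily large prime $q \equiv L + 1 \pmod{2L}$. The subgroup $C \subset \F_q^*$ of index $L$ then has odd order. Hence $\gamma \mapsto -\gamma$ is an involution without fixed points on the $L$ cosets of $C$.

We assign a coset $\gamma(p, p')$ to each pair in $\bigcup_{i,j} D_{ij}$, in such a way that $\gamma$ is injective on each $D_{ij}$ and:
$$\gamma(p', p) = -\gamma(p, p').$$
For $i < j$ take any injection on $D_{ij}$; it determines $\gamma$ on $D_{ji}$. On $D_{ii}$, reversal of pairs is an involution without fixed points and with at most $L/2$ orbits. We send these orbits to distinct pairs $\{\gamma, -\gamma\}$.

Applying Lemma \ref{lem-Weil} to one symbol at a time, we find elements $x_p \in \F_q$ such that $x_p - x_{p'} \in \gamma(p, p')$ for any two distinct symbols of the same $S_k$. In particular the $x_p$, $p \in S_k$, are distinct. Let $\mathcal{F}$ consist of the following sets:
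\begin{align*}
F(z) &= I \times \{z\}, && z \in \F_q,\\
F(k, a, b) &= \{(i(p), a + b x_p) \mid p \in S_k\}, && 1 \leq k \leq s,~ a \in \F_q,~ b \in C.
\end{align*}
Their types are $\one$ and $m_k$ respectively. This proves (b) and shows that each set has at least $|I| \geq 2$ points.

Let $(i, z)$ and $(j, z')$ be distinct points. If $z = z'$, they lie in $F(z)$ and in no other set of the list, because the second coordinates of the points of $F(k,a,b)$ are distinct. Suppose that $z \neq z'$ and that both points lie in $F(k, a, b)$, where they correspond to the symbols $p$ and $p'$. Then $(p, p') \in D_{ij}$ and:
$$z - z' = b(x_p - x_{p'}) \in \gamma(p, p').$$
As $\gamma$ is injective on $D_{ij}$, the two points determine $(p, p')$, and hence $k$. They then determine $b = (z - z')/(x_p - x_{p'})$ and $a = z - bx_p$. This proves (a). It also shows that the listed sets are distinct and that none of them is $E$.

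Finally, for each $k$ there are $q(q-1)/L$ sets $F(k, a, b)$. By \eqref{equ-squares},
$$q^2 J - \sum_{F \in \mathcal{F}} m(F) m(F)^\top = (q^2 - q) J - \frac{q(q-1)}{L} \sum_k m_k m_k^\top = \frac{q(q-1)}{L}\, \mu W.$$
So (c) holds with $\lambda = \mu q (q-1)/L$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th-network}]
Let $\M$ be the matroid on $E = I \times \F_q$ whose lines are the members of $\mathcal{F}$ together with all pairs of points contained in no member of $\mathcal{F}$. By Proposition \ref{prop-packing}(a), it is a simple matroid of rank three. Put $a_x = v_i$ for each point $x$ of colour $i$. By \eqref{equ-relation} we have $\sum_{x \in E} a_x = 0$, so the $a_x$ define a homomorphism $\pi$. By \eqref{equ-relation} and Proposition \ref{prop-packing}(b), $a_F = 0$ for all $F \in \mathcal{F}$.

For $i \neq j$, the number of pairs with colours $i$ and $j$ which lie in no member of $\mathcal{F}$ is:
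$$q^2 - \sum_{F \in \mathcal{F}} m(F)_i\, m(F)_j = \lambda W_{ij}.$$
Pairs of points of the same colour contribute nothing to the sum in Lemma \ref{lem-collapse}, since $[v_i, v_i] = 0$. That lemma therefore gives $\pi_* \Sigma_\M = \lambda \sum_{i<j} W_{ij} [v_i, v_j]$.
\end{proof}

\section{A converse to the Alexandrov--Fenchel inequality} \label{sec-converse}
Call a lattice polytope $P$ \emph{adapted} to a tropical surface $Z$ if it contains $0$ in its interior and its normal fan contains a subdivision of $Z$ as a subfan. Adapted polytopes exist, and their normal fans can be taken to refine any given complete rational fan. For instance, one can use the zonotope of a sufficiently large rational hyperplane arrangement.

\begin{lemma} \label{lem-adapted}
Let $P$ be adapted to $Z$. Let $v_i$ and $W$ be the primitive ray generators and the intersection matrix of the corresponding subdivision, and put $\ell_i = u_P(v_i)$. Then $\ell > 0$ and $W\ell > 0$. In particular, $Z \cdot P \cdot P = \ell^\top W \ell > 0$.
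\end{lemma}
\begin{proof}
We have $\ell > 0$ because $0$ is an interior point of $P$. Let $\alpha$ be a relative interior point of the facet of $P$ with inner normal $v_i$. The function $u_P + \langle \cdot, \alpha \rangle$ vanishes on the ray of $v_i$ and is positive elsewhere. By \eqref{equ-balancing},
$$(W\ell)_i = \sum_{j \neq i} W_{ij} \big(u_P(v_j) + \langle v_j, \alpha \rangle\big).$$
This is positive, since $v_i$ lies on at least one two-dimensional cone of $Z$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th-main}]
(a) $\Rightarrow$ (b). Given two piecewise linear functions, choose an adapted polytope $P$ such that both belong to the space $V$ of functions which are linear on the cones of its normal fan. If $f \in V$ is rational, then for small rational $\epsilon > 0$ we have $u_P + \epsilon f = u_Q$ with $Q$ a rational polytope. Expanding \eqref{equ-AF} for $P$ and a lattice multiple of $Q$ gives:
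$$(Z \cdot u_P \cdot f)^2 \geq (Z \cdot P \cdot P)(Z \cdot f \cdot f).$$
By continuity this holds for all $f \in V$. Every plane in $V$ contains a nonzero $f$ with $Z \cdot u_P \cdot f = 0$. Since $Z \cdot P \cdot P > 0$, such an $f$ satisfies $Z \cdot f \cdot f \leq 0$.

(b) $\Rightarrow$ (c). Take $(W, v)$ as in Lemma \ref{lem-adapted}. Any assignment of values to the $v_i$ extends to a piecewise linear function on $N_\R$ which is linear on the cones of this subdivision. So by (b) and \eqref{equ-standard}, $W$ has at most one positive eigenvalue. By Lemma \ref{lem-adapted} it has exactly one, and the network is hyperbolic. Now apply Theorem \ref{th-network}.

(c) $\Rightarrow$ (d). Let $k = |E| - 1$. The lattice dual to $\Z^E/\Z\one$ consists of the integer vectors with coordinate sum zero, and we identify it with $\Z^k$. Let $\P$ be the dual matroid of $\M$, which has rank $k-2$. We place its ground set at the standard basis vectors of $\Z^E$, translated into this lattice by subtracting one of them. The class of $\Sigma_\M$ is the product $\prod_{i=1}^{k-2} [\Delta_i - \Delta_{i-1}]$ formed from the characteristic polytopes of $\P$ (see \cite{Huh}, \cite[Appendix III]{BEST} and \cite[Sections 7 and 9]{KKS}). Let $\iota$ be the transpose of $\pi$, so that $u_P \circ \pi = u_{\iota P}$. The projection formula gives:
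$$\lambda\, Z \cdot P \cdot Q = \Sigma_\M \cdot \iota P \cdot \iota Q = k! \MVol_k(\h_\P, \iota P, \iota Q).$$

(d) $\Rightarrow$ (a). This is Theorem \ref{th-KKS}.
\end{proof}

Proposition \ref{prop-easy} also gives (c) $\Rightarrow$ (a) directly. So the equivalence of (a), (b) and (c) does not use the Hodge theory of matroids.

\begin{proof}[Proof of Corollary \ref{cor-main}]
Part (a) is the case $d = 2$ of (b). In (b), the number $Z \cdot P \cdot Q$ is the intersection number of the nef divisors of $C_1, \ldots, C_{d-2}, P, Q$ on the closure of $Y$ in a sufficiently refined projective toric variety. This closure is irreducible, so \eqref{equ-AF} is the Khovanskii--Teissier inequality, which holds in every characteristic (\cite[Section 1.6]{Lazarsfeld}). Now apply Theorem \ref{th-main}.
\end{proof}

\begin{remark} \label{rem-nonrep}
One cannot require $\M$ in Theorem \ref{th-main}(c) to be representable over $\C$. If it is, then by \cite{ST} the support of $Z$ is the tropicalization of an irreducible complex surface. This fails when $Z$ is the Bergman fan of the Fano matroid, which is not algebraic in characteristic zero (see \cite{Yu}). So the converse holds only because Theorem \ref{th-KKS} allows non-representable polymatroids.
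\end{remark}

\section{Extension to valuations on convex bodies} \label{sec-valuations}
In this section we prove Theorem \ref{th-valuations}. Let $\phi$ be a nonzero valuation as in the theorem (the zero valuation is a matroid area, with $\pi = 0$). By McMullen's theorems (\cite{McMullen}, see also \cite[Section 6.3]{Schneider}), $\phi$ is continuous and $\phi(K) = \phi(K, K)$ for a unique symmetric function $\phi(K, K')$ which is Minkowski linear and translation invariant in each argument. Differentiating $\phi(K + tK')$ at $t = 0$ shows that $\phi(K, K')$ increases with $K'$. In particular it is nonnegative. Squaring the Brunn--Minkowski inequality, we see that it is equivalent to:
\begin{equation} \label{equ-AF-phi}
\phi(K, K')^2 \geq \phi(K, K)\, \phi(K', K').
\end{equation}
By Proposition \ref{prop-easy}, matroid areas satisfy the Brunn--Minkowski inequality, and so do their limits. For the rest of the section we assume \eqref{equ-AF-phi}, and we approximate $\phi$ by hyperbolic networks.

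\subsection{Markov semigroup associated to a valuation}
Fix a Euclidean structure. Let $B \subset M_\R$ be the unit ball and $\Sph \subset N_\R$ the unit sphere. We identify positively homogeneous functions of degree one with their restrictions to $\Sph$, so that $u_B = 1$. By monotonicity $\phi(B) > 0$, and we normalize $\phi(B) = 1$.

For $f \in C^\infty(\Sph)$ put $D^2 f = \nabla^2 f + f \,\mathrm{Id}$, a field of symmetric forms on the tangent spaces of $\Sph$. The function $f$ is of the form $u_K$ if and only if $D^2 f \geq 0$. Hence $\phi$ extends to a symmetric bilinear form on differences of functions $u_K$, and these include all smooth functions.

By monotonicity, each $\phi(u_K, \cdot)$ is a positive functional, and so it is given by a measure on $\Sph$. Let $\nu$ be the probability measure corresponding to $B$, and write $(\cdot, \cdot)$ for the inner product of $L^2(\nu)$. If $f$ is smooth and $c$ is large, then $D^2(c \pm f) \geq 0$. So the measure $\phi(f, \cdot)$ lies between $-c\nu$ and $c\nu$, and there is a bounded function $Af$ with:
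$$\phi(f, g) = (Af, g), \quad \forall f, g \in C^\infty(\Sph).$$
By symmetry, $Af$ depends only on the class of $f$ in $L^2(\nu)$. Thus $A$ is a densely defined symmetric operator. We have $A1 = 1$, and $A$ kills linear functions by translation invariance. In particular, linear functions are orthogonal to $1$. Applying \eqref{equ-AF-phi} to the bodies given by $1$ and $c + f$, we get:
\begin{equation} \label{equ-gap}
(Af, f) \leq (f, 1)^2.
\end{equation}

The valuation property enters through the following lemma.

\begin{lemma}[Maximum principle] \label{lem-max}
Let $f_k$ be finitely many smooth functions and $g_k$ continuous functions on $\Sph$. If $\sum_k g_k D^2 f_k \geq 0$ everywhere, then $\sum_k g_k A f_k \geq 0$ almost everywhere with respect to $\nu$.
\end{lemma}
\begin{proof}
We first show that $\phi(f, g) = 0$ if $f$ and $g$ are smooth with disjoint supports. By bilinearity we may assume that they are nonnegative and small in $C^2$. Then $1 - f = u_K$ and $1 - g = u_{K'}$ for convex bodies $K, K' \subset B$. The minimum $1 - f - g$ of these two functions is also convex, so it equals $u_{K \cap K'}$. For $\alpha \in B$, the set of $\xi \in \Sph$ with $-\langle \xi, \alpha \rangle > u_{K \cap K'}(\xi)$ is cut out by an open convex cone, and hence is connected. It is contained in $\{f > 0\} \cup \{g > 0\}$, so it misses one of these two sets. This means that $\alpha \in K$ or $\alpha \in K'$. Thus $K \cup K' = B$, and the valuation identity for $K$ and $K'$ reduces to $\phi(f, g) = 0$. It follows that $Af$ vanishes almost everywhere on any open set where $f$ vanishes.

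Next suppose that $D^2 f$ is positive definite at a point $\xi$. There is an ellipsoid $K$ such that $u_K$ has the same $2$-jet as $f$ at $\xi$. Let $\eta$ be a cutoff function at scale $r$ which equals $1$ near $\xi$. The $C^2$ norm of $\eta (f - u_K)$ is $O(r)$. So for small $r$, the function $u_K + \eta(f - u_K)$ comes from a convex body, and it agrees with $f$ near $\xi$. By the previous paragraph, $Af \geq 0$ almost everywhere near $\xi$.

Now fix $\xi \in \Sph$ and $\epsilon > 0$, and apply this to $f = \epsilon + \sum_k g_k(\xi) f_k$. Since the $g_k$ are continuous and the $Af_k$ are bounded, we get $\sum_k g_k A f_k \geq -2\epsilon$ almost everywhere near $\xi$. As $\xi$ and $\epsilon$ are arbitrary, the lemma follows.
\end{proof}

\begin{proposition} \label{prop-semigroup}
There are self-adjoint operators $H_t$, $t > 0$, on $L^2(\nu)$ with the following properties.
\begin{itemize}
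\item[(a)] $H_t$ is bounded, preserves nonnegative functions and satisfies $H_t 1 = 1$.
\item[(b)] $H_t f = e^{-t} f$ for linear $f$, and $(H_t f, f) \leq e^{-t} (f, f)$ for all $f$ orthogonal to $1$.
\item[(c)] Put $A_t = (e^t H_t - 1)/t$. Then $(A_t f, g) \to \phi(f, g)$ as $t \to 0$, for all smooth $f$, $g$.
\end{itemize}
\end{proposition}
\begin{proof}
For smooth $f$ consider the quadratic form
$$\E(f) = (f - Af, f) = \frac{1}{2} \int \big(A(f^2) - 2f Af + f^2 A1\big) \, d\nu.$$
We have $D^2(f^2) - 2f D^2 f + f^2 D^2 1 = 2\, df \otimes df$. So Lemma \ref{lem-max} gives $0 \leq \E(\theta \circ f) \leq \E(f)$ for every smooth $\theta: \R \to \R$ with $|\theta'| \leq 1$. Thus $\E$ is a Markovian form. It is closable, being the form of the nonnegative symmetric operator $1 - A$.

The closure of a closable Markovian form is Markovian, and the semigroup of a closed Markovian form preserves nonnegative functions (\cite[Theorems 3.1.1 and 1.4.1]{FOT}). This semigroup is $H_t = e^{-tG}$, where $G$ is the Friedrichs extension of $1 - A$. Since $G$ extends $1 - A$, we obtain (c) and the equalities in (a) and (b). By \eqref{equ-gap} we have $\E(f) \geq (f,f) - (f,1)^2$, and this passes to the closure. Hence $G \geq 1$ on the orthogonal complement of $1$, which gives the inequality in (b).
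\end{proof}

\subsection{Approximation by networks}

\begin{proposition} \label{prop-discrete}
Fix $t > 0$. There is a sequence of hyperbolic networks $(W, v)$ along which the lengths of the $v_i$ tend to $1$ uniformly, and:
$$\sum_{i,j} W_{ij} f(v_i) g(v_j) \to (A_t f, g)$$
for all continuous functions $f$, $g$ on $N_\R$.
\end{proposition}
\begin{proof}
Partition $\Sph$ into finitely many Borel sets of diameter at most $\delta$, and let $U_i$, $i \in I$, be those of positive measure. Let $v_i$ be the barycenter of $\nu$ on $U_i$, and let $\chi_i$ be the indicator function of $U_i$. Let $\Pi$ be the orthogonal projection of $L^2(\nu)$ onto the span $V$ of the $\chi_i$. For a linear function $f$ we have $\Pi f = \sum_i f(v_i) \chi_i$. Below, $\delta$ is small, and the implied constants depend only on $t$ and $\nu$.

Let $X$ be the restriction of $\Pi A_t$ to $V$. By Proposition \ref{prop-semigroup}:
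\begin{itemize}
\item $(X\chi_i, \chi_j) \geq 0$ for $i \neq j$;
\item $X1$ is a positive multiple of $1$;
\item $X$ is negative semidefinite on the orthogonal complement of $1$.
\end{itemize}
We perturb $X$ so that it also satisfies the balancing condition.

Let $V_1 \subset V$ be the image under $\Pi$ of the linear functions. It is orthogonal to $1$. Let $R_0$ and $R_1$ be the orthogonal projections of $V$ onto the constants and onto $V_1$. For a fixed linear $f$, we have $A_t f = 0$ and $\|\Pi f - f\|_\infty = O(\delta)$. Both $\Pi$ and $H_t$ are contractions of $L^\infty(\nu)$, so $\|X \Pi f\|_\infty = O(\delta)$.

Apply $\Pi$ to a fixed orthonormal basis of the space of linear functions in $L^2(\nu)$, and orthonormalize the result. This gives an orthonormal basis $\{e_a\}$ of $V_1$ with $\|e_a\|_\infty = O(1)$ and $\|X e_a\|_\infty = O(\delta)$. Hence the integral kernel $\sum_a e_a \otimes e_a$ of $R_1$ is bounded in absolute value by a constant $c$ independent of $\delta$. Likewise, the integral kernels of $XR_1$, $R_1X$ and $R_1XR_1$ are $O(\delta)$. Put:
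$$X' = (1 - R_1) X (1 - R_1) + \sqrt{\delta}\, \big((c+1) R_0 + R_1 - 1\big), \qquad W_{ij} = (X' \chi_i, \chi_j).$$
For $i \neq j$ we have:
$$W_{ij} \geq \nu(U_i)\nu(U_j)\big(\sqrt{\delta} - O(\delta)\big) > 0.$$
The operator $X'$ kills $V_1$, which is \eqref{equ-balancing}. It sends $1$ to a positive multiple of $1$, so $W\one > 0$. For $y \in V$ orthogonal to $1$ we have $(X'y, y) \leq -\sqrt{\delta}\, \|(1 - R_1) y\|^2$. So $W$ has exactly one positive eigenvalue, and its null space is exactly $V_1$.

As $\delta \to 0$, the norm of $X' - X$ tends to $0$. Moreover $\sum_i f(v_i)\chi_i \to f$ in $L^2(\nu)$ for every continuous $f$. Since $A_t$ is bounded, this gives the stated limit.

It remains to make the data rational. Regard $v$ as a matrix with rows $v_i$, whose column space is $V_1$. Approximate it by a rational matrix $v'$ of the same rank. The column space $V_1'$ of $v'$ is a rational subspace close to $V_1$. The symmetric matrices which kill $V_1'$ form a rational subspace containing matrices close to $W$, so we can choose a rational one, $W'$, close to $W$. If the approximation is close enough, then $W'$ has positive off-diagonal entries and $W'\one > 0$. It also has the same signature as $W$, because the nonzero eigenvalues keep their signs and $\dim V_1' = \dim \ker W$. So $(W', v')$ is a hyperbolic network. Choosing the approximations so that $\sum_{i,j} |W'_{ij} - W_{ij}|$ and $\max_i |v'_i - v_i|$ tend to $0$, we preserve the limit.
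\end{proof}

\begin{proof}[Proof of Theorem \ref{th-valuations}]
Let $K$ be a convex body such that $f = u_K$ is smooth on $\Sph$. There is a constant $c_K$ such that, for all vectors $v$, $v'$ with lengths between $3/4$ and $5/4$:
\begin{equation} \label{equ-cov}
0 \leq \cov_{f,f}(v, v') \leq c_K |v - v'|^4.
\end{equation}
Indeed, if $|v - v'| \leq 1$, the segment from $v$ to $v'$ stays at distance at least $1/4$ from the origin, and so $\dot f$ varies by $O(|v - v'|^2)$ along it. If $|v - v'| > 1$, it is enough to note that $f$ is Lipschitz.

Expand $|\xi - \xi'|^4 = \sum_k g_k(\xi) f_k(\xi')$, where the $f_k$ and $g_k$ are polynomials, and put $\epsilon(t) = \sum_k (A_t f_k, g_k)$. For fixed $\xi \in \Sph$, the function $\xi' \mapsto |\xi - \xi'|^4$ has zero $2$-jet at $\xi$. Hence $\sum_k g_k D^2 f_k = 0$ on $\Sph$. Lemma \ref{lem-max}, applied with both signs, gives $\sum_k \phi(f_k, g_k) = 0$. By Proposition \ref{prop-semigroup}(c), $\epsilon(t) \to 0$ as $t \to 0$.

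Along the sequence of networks in Proposition \ref{prop-discrete} we have $\sum_{i,j} W_{ij} |v_i - v_j|^4 \to \epsilon(t)$. So Lemma \ref{lem-network} and \eqref{equ-cov} give:
$$\limsup \big| Z(W, v) \cdot K \cdot K - (A_t f, f) \big| \leq c_K\, \epsilon(t).$$
As $t \to 0$, the right side tends to $0$ and $(A_t f, f) \to \phi(K)$.

Fix a countable dense family of convex bodies $K$ with $u_K$ smooth on $\Sph$, which includes $B$. A diagonal argument yields hyperbolic networks whose fans $Z_1, Z_2, \ldots$ satisfy $Z_l \cdot K \cdot K \to \phi(K)$ for every $K$ in this family. If $K, K' \subset rB$ are at Hausdorff distance $\delta$, then monotonicity and bilinearity give:
$$|Z_l \cdot K \cdot K - Z_l \cdot K' \cdot K'| \leq 2 r \delta \, (Z_l \cdot B \cdot B).$$
The last factor is bounded and $\phi$ is continuous, so the convergence holds for all convex bodies. By Theorem \ref{th-network}, each function $K \mapsto Z_l \cdot K \cdot K$ is a matroid area.
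\end{proof}

\end{document}
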